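# The Price of Polynomial Time in Lipschitz Convex Optimization: Tight Bounds for General Geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the first-order oracle complexity of Lipschitz convex optimization can be attained in polynomial time when the domain is an arbitrary convex body. Martínez-Rubio and Guzmán recently showed that it can in the $\ell_p/\ell_q$ setting. We show that in general it cannot, and we determine the worst-case loss. We construct a norm on $\mathbb R^d$, within a factor $O(\log d)$ of a Euclidean one, for which $O(\log^3 d)$ queries reach accuracy $\Theta(1/\sqrt{\log d})$. Yet every algorithm that evaluates the norm and its dual polynomially many times needs $\widetilde\Omega(\sqrt d)$ queries. Conversely, a single polynomial-time bundle method is within a factor $\widetilde O(\sqrt d/\varepsilon^2)$ of the fat-shattering lower bound in every geometry, at relative accuracy $\varepsilon$. At inverse-polylogarithmic accuracy, the price of polynomial time is therefore $\widetilde\Theta(\sqrt d)$. For Euclidean-Lipschitz objectives the price is dimension-free: polynomial time suffices for the cube of the oracle complexity, up to logarithmic factors, and the exponent three is optimal. If one-way permutations exist, an exponential gap persists for explicit, efficiently computable norms.

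## 1 Introduction

Oracle complexity measures an optimization method by the number of times it evaluates the objective and a subgradient [NY83]. All other computation is free. For the classical problem classes this convention costs nothing, because the optimal methods, such as mirror descent and cutting planes, also run in polynomial time.

Recent work has moved beyond those classes. Bullins, Guzmán, Martínez-Rubio and Molina [BGMM26] bound the oracle complexity for a general domain $\mathcal X$ and subgradient set $\mathcal G$ through the sequential fat-shattering dimension, using an exponential-time algorithm. Martínez-Rubio and Guzmán [MG26] attain these rates in polynomial time for $\ell_q$-Lipschitz functions on an $\ell_p$ ball, which settles the nonsmooth case of a COLT open problem [Guz15] efficiently. Their method queries a stable selector of the sublevel sets of a bundle, and the selector is designed for the pair $(p,q)$.

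This leaves the general question. *Given a convex body, can one efficiently find and run a method whose number of queries is nearly optimal for that body? If not, how much must be lost?* Cutting planes always suffice with $\widetilde O(d)$ queries. To our knowledge, no efficient method was known to improve on this for all geometries of small oracle complexity, and no obstruction was known either.

We answer both questions. The obstruction is that a body can reveal its shape one direction at a time. We build a unit ball from hidden orthonormal vectors $v_1,\dots,v_T$. An algorithm that knows them can precondition and finish at once. An algorithm that has seen only $v_1,\dots,v_s$ receives the same answers about the ball as if the later vectors did not exist. Each first-order query then reveals one more vector, for up to $T\approx\sqrt d$ steps.

The matching algorithm stores cuts at *independent random* points. A batch whose size is governed by the ordinary fat-shattering dimension forces every remaining candidate to satisfy almost all cuts from the same distribution. A stable selector chooses the next candidate. Its total movement is $\widetilde O(d)$ in isotropic position, and acceleration turns this into $\widetilde O(\sqrt d)$ batches.

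**Contributions.**

1. We prove an unconditional gap between oracle complexity and efficient oracle complexity: $\operatorname{polylog}(d)$ against $\widetilde\Omega(\sqrt d)$ (Theorem 2). It holds in the classical dual setting, for a nearly Euclidean norm. Under a standard cryptographic assumption, a gap also holds for explicit norms (Theorem 5).
2. We give one efficient algorithm, which does not know $\mathcal G$, that matches the factor $\sqrt d$ in every geometry at inverse-polylogarithmic accuracy (Theorem 3).
3. For Euclidean-Lipschitz objectives on arbitrary domains, we show that the worst-case efficient complexity is the cube of the oracle complexity, up to logarithmic factors (Theorem 4).

### 1.1 Further related work

**Universality of mirror descent.** A suitable regularizer makes mirror descent nearly optimal for online learning in broad generality [SST11]. Gatmiry, Schneider and Jegelka [GSJ24] compute a nearly optimal regularizer in time exponential in $d$. Theorem 2 shows that exponential cost is unavoidable with oracle access to the geometry, for algorithms of any form. Computational separations for other online problems appear in [Blu94, HK16].

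**Hidden directions.** Our objective is Nemirovski's staggered maximum of linear functions [Nem94]. It underlies the lower bounds for parallel optimization in [BJLLS19, DG20], and a threshold of $\sqrt d$ also appears in [BJLLS19]. Those works hide the objective within a known geometry. We hide a geometry in which the objective is easy. Concealing one spike inside a ball is a classical device [BGKKLS01], as is the dyadic factorization of partial sums. Our construction conceals a whole sequence of spikes, even after the earlier ones are known.

**Stable selectors and acceleration.** The use of selector movement in a bundle method, and the Gaussian argument in Lemma 8, come from [MG26], building on the Steiner point analysis of [BKLLS20]. Movement is coupled with acceleration for smooth objectives in [MBGM26]; see also [Log+26]. We use the averaging scheme of [Lan15, Cut19] and randomized smoothing [DBW12]. The link between sampled cuts and fat-shattering is studied in [BGMM26]. Section 5 draws on centroid cuts for log-concave priors [BV04, GNT04] and on greedy subspace selection [BCDDPW11].

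## 2 Setting and main results

We write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, and $Z$ for a standard Gaussian vector. The letters $c,C$ denote positive universal constants that may change between occurrences. The notation $\widetilde O$ hides powers of $\log d$, $\log(1/\varepsilon)$ and $\log(1/\delta)$.

The domain $\mathcal X\subset\mathbb R^d$ is a convex body with $0$ in its interior. Its support function is $h_{\mathcal X}$ and its gauge is $\|\cdot\|_{\mathcal X}$. The set $\mathcal G=-\mathcal G$ is compact and convex. The class $\mathcal F(\mathcal X,\mathcal G)$ consists of the convex $f:\mathbb R^d\to\mathbb R$ with $\partial f(x)\subseteq\mathcal G$ for all $x\in\mathcal X$, and $f^\star=\min_{\mathcal X}f$.

A *first-order query* at $x\in\mathcal X$ returns $f(x)$ and some $g\in\partial f(x)$, hence the tangent $a_x(z)=f(x)+\langle g,z-x\rangle$. Outputs must also lie in $\mathcal X$. The *oracle complexity* $\mathrm{Opt}(\varepsilon)$ is the least number of queries with which a randomized algorithm finds an $\varepsilon$-minimizer of every $f\in\mathcal F(\mathcal X,\mathcal G)$ with probability at least $2/3$. Such an algorithm knows $\mathcal X$ and $\mathcal G$ completely and has unlimited time.

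Vectors $g_1,\dots,g_k\in\mathcal G$ are *$\alpha$-shattered* if there are thresholds $b_i$ such that, for every $s\in\{\pm1\}^k$, some $x\in\mathcal X$ satisfies $s_i(\langle g_i,x\rangle-b_i)>\alpha/2$ for all $i$. The largest such $k$ is $\mathrm{fat}_\alpha$, and it is at most $d$.

**Fact 1** ([SS12]; for randomized algorithms, [MG26]). $\mathrm{fat}_{2\varepsilon}\le 3\,\mathrm{Opt}(\varepsilon)+2$.

An algorithm with limited time needs an interface to $\mathcal X$. A *geometric call* returns the value and a subgradient of $h_{\mathcal X}$ or of $\|\cdot\|_{\mathcal X}$ at a chosen point. This includes membership, separation and linear optimization. The algorithm also receives radii with $r_{\rm in}B\subseteq\mathcal X\subseteq RB$. It is *efficient* if its running time in the real-arithmetic model is polynomial in $d$, $1/\varepsilon$, $\log(1/\delta)$ and the logarithms of the radii, where $\delta$ is its failure probability.

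**Theorem 2** (Efficiency costs $\sqrt d$). *Let $Q\ge d\ge2$ and let $T$ be an integer with $1\le T\le c\sqrt{d/(\log Q\,\log d)}$. There are a random norm on $\mathbb R^d$, with unit ball $\mathcal X$ and dual ball $\mathcal G$, and a random $f\in\mathcal F(\mathcal X,\mathcal G)$ with the following properties.*

*(a) The norm is within a factor $C\log d$ of an inner-product norm, and $\mathrm{Opt}(\varepsilon)\le C\varepsilon^{-2}\log^2d$ for all $\varepsilon\in(0,1)$.*

*(b) Every randomized algorithm that makes at most $Q$ geometric calls and fewer than $T$ first-order queries has error at least $c/\sqrt{\log d}$ with probability at least $0.9$.*

Thus a polylogarithmic number of queries requires $\exp(d/\operatorname{polylog}d)$ geometric calls. By online-to-batch conversion, every efficient online linear learner has regret $\widetilde\Omega(T)$ on some such ball at a horizon $T=\widetilde\Theta(\sqrt d)$. The minimax regret there is $\widetilde O(\sqrt T)$.

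**Theorem 3** (A universal efficient algorithm). *Normalize so that $\langle g,x-x'\rangle\le1$ for all $g\in\mathcal G$ and $x,x'\in\mathcal X$, and let $\varepsilon,\delta\in(0,1/2)$. There is an efficient algorithm, independent of $\mathcal G$, that with probability at least $1-\delta$ finds an $\varepsilon$-minimizer of $f\in\mathcal F(\mathcal X,\mathcal G)$ using*
$$\widetilde O\big(\sqrt d\,\varepsilon^{-2}\,(1+\mathrm{fat}_{c\varepsilon})\big)$$
*first-order queries.*

By Fact 1, this is $\widetilde O(\sqrt d\,\varepsilon^{-2})$ times $1+\mathrm{Opt}(c\varepsilon/2)$. Theorem 2 shows that the factor $\sqrt d$ cannot be improved beyond logarithms.

**Theorem 4** (The cubic law). *Let $\mathcal G=B$.*

*(a) There is an efficient algorithm that, for every $\mathcal X\subseteq RB$, finds an $\varepsilon$-minimizer with probability at least $1-\delta$ using*
$$O\big((1+\mathrm{Opt}(\varepsilon))^3\log^4(2+R/\varepsilon)\big)$$
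*first-order queries.*

*(b) Let $T\ge2$, $Q\ge1$ and $d\ge CT^2\log(QT)$. There are a random symmetric body $\mathcal X\subseteq(\sqrt T+1)B$ with $\mathrm{Opt}(1/4)=O(T^{1/3}\log T)$ and a random $f\in\mathcal F(\mathcal X,B)$ with the following property. Every randomized algorithm that makes at most $Q$ geometric calls and fewer than $T$ first-order queries has error above $1/2$ with probability at least $0.9$.*

Finally, the gap does not depend on black-box access to $\mathcal X$.

**Theorem 5** (Explicit norms). *Assume that one-way permutations exist. For infinitely many $d$ there is a random pair of a norm and a function as in Theorem 2(a) with the following properties.*

*(a) The norm has a description of length at most $d$, from which it and its dual can be evaluated to any precision in polynomial time.*

*(b) A probabilistic polynomial-time algorithm that receives this description and makes fewer than $d^{1/6}$ first-order queries reaches error $c/\sqrt{\log d}$ with only negligible probability.*

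## 3 Hiding the geometry

All three lower bounds use one construction. Let $N$ be a norm on $\mathbb R^T$ and let $A\ge1$ satisfy
$$N(e_i)\le A\quad(1\le i\le T),\qquad \Big|\sum_{i}\alpha_i\Big|\le N(\alpha)\quad(\alpha\in\mathbb R^T).\tag{1}$$
Fix $0<\rho\le1/(6AT)$ and set
$$r_t=2A\rho(2T-t),\qquad\gamma=3\rho r_0 .$$
Then $r_0=4A\rho T\le2/3$ and $r_T=r_0/2$. For orthonormal $v_1,\dots,v_T\in\mathbb R^d$, write $\pi_t\xi=(\langle v_1,\xi\rangle,\dots,\langle v_t,\xi\rangle,0,\dots,0)\in\mathbb R^T$, and define
$$h_s(\xi)=\max_{0\le t\le s}\big\{N(\pi_t\xi)+r_t|\xi|\big\},\qquad \phi_s(x)=\max_{1\le t\le s}\big\{\langle v_t,x\rangle-\gamma t\big\}.\tag{2}$$
The domain $\mathcal X$ is the symmetric body with support function $h_T$, and the objective is $\phi_T$. Every oracle returns the subgradient of least Euclidean norm.

Geometrically, $\mathcal X$ is the convex hull of $T+1$ sets. The $t$-th depends only on $v_1,\dots,v_t$ and is thickened by a ball of radius $r_t$. In a direction nearly orthogonal to $v_{t+1}$, passing to the next set loses more in thickness than it gains.

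To make this precise, call the part of a run after exactly $s$ first-order queries *stage $s$*. In the *truncated run*, geometric calls in stage $s$ are answered for the body with support function $h_s$. The first-order query that ends the stage is answered with $\phi_{s+1}$. We cut this run off at the algorithm's budget. Each action in stage $s$ has a *probe*:

- for a call to the support function at $\xi$, the probe is $\xi$;
- for a call to the gauge, it is the returned subgradient;
- for a first-order query or an output $x$, it is the component of $x$ orthogonal to $v_1,\dots,v_s$.

A probe $\xi$ of stage $s$ is *blind* if $|\langle v_i,\xi\rangle|\le\rho|\xi|$ for all $i>s$.

**Lemma 6** (Blind runs fail). *If $\xi$ is blind at stage $s$, then $h_T(\xi)=h_s(\xi)$. Suppose that an algorithm makes fewer than $T$ first-order queries and that all probes of its truncated run are blind. Then its true run equals its truncated run, and its error on $\phi_T$ exceeds $1/2$.*

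For Theorems 2 and 5 we need an inner-product norm $N$ for which truncation is almost bounded. Let $T=2^{L-1}$, and let $I$ range over the dyadic subintervals of $\{1,\dots,T\}$. Put
$$N(\alpha)^2=\sum_I\Big(\sum_{i\in I}\alpha_i\Big)^2 .\tag{3}$$

**Lemma 7** (The dyadic instance). *The norm (3) satisfies (1) with $A=\lceil\sqrt L\rceil$. For every choice of $v_1,\dots,v_T$, the norm $\|\cdot\|_{\mathcal X}$ is within a factor $3L$ of an inner-product norm, and $\phi_T/(2A)$ is $1$-Lipschitz for it. With $\mathcal G$ the dual ball, $\mathrm{Opt}(\varepsilon)\le CL^2/\varepsilon^2$.*

## 4 The sampled bundle algorithm

We use the normalization of Theorem 3. It implies that $f$, every tangent, and every maximum of tangents vary by at most $1$ on $\mathcal X$. By Fact A.1, an affine change of coordinates gives
$$cB\subseteq\mathcal X\subseteq CdB,\qquad\mathbb E\|Z\|_{\mathcal X}\le L_d,\qquad\mathbb E\,h_{\mathcal X}(Z)\le dL_d,\tag{4}$$
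where $L_d=C\log^C(2d)$. For a nonempty compact convex $K\subseteq\mathcal X$, define the selector
$$\mathsf C(K)=\mathbb E\ \operatorname*{arg\,max}_{x\in K}\Big\{\langle Z,x\rangle-\frac{|x|^2}{2d^2}\Big\}\in K .$$

**Lemma 8** (Movement). *For nested sets $\mathcal X\supseteq K_0\supseteq\dots\supseteq K_J$,*
$$\sum_{t=1}^J|\mathsf C(K_t)-\mathsf C(K_{t-1})|\le CdL_d\sqrt{\log(2J)} .$$

Fix an accuracy $\eta\in(0,1/2)$ and a failure parameter $\delta'$, and set
$$\sigma=\frac1{L_d+C\sqrt{\log(1/\eta)}},\qquad M=CdL_d\sqrt{\log(2d/\eta)},\qquad\tau=\eta\sqrt{\sigma/M},$$
$$J=\lceil\tau^{-1}\log(2/\eta)\rceil,\qquad n_0=\lceil\eta^{-1}\log(1/\delta')\rceil .$$
Let $\xi$ be $\sigma Z$ conditioned on lying in $\mathcal X$. For $y\in\mathcal X$, let $P_y$ be the law of $(1-\eta)y+\eta\xi$, and put $F(y)=\mathbb E_{x\sim P_y}f(x)$. Since $P_y$ has a density, $f$ is almost surely differentiable at a sampled point, so its tangent is unique.

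**Lemma 9** (Smoothing and averaging). *For $y,y',z\in\mathcal X$, we have $|F(y)-f(y)|\le\eta$ and*
$$\mathrm{TV}(P_y,P_{y'})\le2\eta+\frac{|y-y'|}{2\eta\sigma}.$$
*If $y'=(1-\tau)y+\tau z$, then*
$$F(y')\le(1-\tau)F(y)+\tau\big(\mathbb E_{x\sim P_{y'}}a_x(z)+\eta\big).$$

Write $\widehat{\mathsf C}(K)$ for a point of $K$ within distance $1/J$ of $\mathsf C(K)$.

> **Algorithm 1** (Sampled bundle method at level $\ell\in[f(0)-1,f(0)]$)
>
> Let $m$ be the maximum of the stored tangents, and let $K=\{x\in\mathcal X:m(x)\le\ell+\eta\}$. Whenever tangents are stored, find $b\in\mathbb R$ and $w\in\mathcal X$ with $b\le\min_{\mathcal X}m\le m(w)\le b+\eta/2$. If $b>\ell$, stop and report $f^\star>\ell$.
>
> 1. Store the tangent at $0$, and set $y_0=z_0=\widehat{\mathsf C}(K)$.
> 2. For $t=1,\dots,J$:
>    - (a) Set $\tilde y_t=(1-\tau)y_{t-1}+\tau z_{t-1}$.
>    - (b) Set $z=\widehat{\mathsf C}(K)$, and query $n_0$ fresh independent points $x\sim P_{\tilde y_t}$.
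>    - (c) If one of them has $a_x(z)>\ell+2\eta$, store all $n_0$ tangents and go back to (b).
>    - (d) Set $z_t=z$ and $y_t=(1-\tau)y_{t-1}+\tau z_t$.
> 3. Return $y_J$.

The samples are drawn around $\tilde y_t$, but Lemma 9 needs them around $y_t$. The mismatch is proportional to $\tau|z_t-z_{t-1}|$, and it enters with a second factor of $\tau$. Its total effect is thus of order $\tau^2M$, which permits $\tau\approx d^{-1/2}$.

**Proposition 10.** *Take $\delta'=(\delta\eta/d)^C$. With probability at least $1-\delta$, Algorithm 1 either correctly reports $f^\star>\ell$ or returns a point with $f(y_J)\le\ell+12\eta$. It does so with $\widetilde O(\sqrt d\,\eta^{-2}(1+\mathrm{fat}_{c\eta}))$ queries, and it can be implemented efficiently.*

## 5 Euclidean objectives and the cubic law

Here $\mathcal G=B$. The upper bound in Theorem 4(a) and the estimate of $\mathrm{Opt}$ in Theorem 4(b) use the same routine. It takes a compact convex set $\mathcal Y\subseteq\mathcal X$, a log-concave density $p$, an accuracy $\varepsilon$ and a number of steps $n$.

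> **Algorithm 2** ($\mathrm{Cut}(\mathcal Y,p,\varepsilon,n)$)
>
> Start with $H_0=\mathbb R^d$. For $t=1,\dots,n$:
>
> 1. Find $z_t$ such that every halfspace containing it carries at least a quarter of the $p$-mass of $H_{t-1}$.
> 2. By approximate projection, find either $x_t\in\mathcal Y$ with $|x_t-z_t|\le\varepsilon/4$, or a unit vector $g_t$ with $\langle g_t,y-z_t\rangle\le-\varepsilon/8$ for all $y\in\mathcal Y$.
> 3. In the first case, query $x_t$ and let $g_t$ be the returned subgradient. If $g_t=0$, then $x_t$ is optimal and we stop.
> 4. Set $H_t=H_{t-1}\cap\{y:\langle g_t,y-z_t\rangle\le0\}$.

Put $\varsigma=\varepsilon/(8\sqrt{2\log(2n)})$.

**Lemma 11** (Surviving points are far from the prior). *Suppose that Algorithm 2 completes $n$ steps, and that $w\in\mathcal Y$ satisfies $a_{x_t}(w)\le f(x_t)-\varepsilon/2$ at every queried $x_t$. Then*
$$\mathrm{KL}\big(\mathcal N(w,\varsigma^2I)\,\|\,p\big)\ge n/7-1 .$$

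The efficient algorithm guesses a dimension $k$ and grows a subspace $U$. Each run of Algorithm 2 costs $\widetilde O(k^2)$ queries. It either solves the problem or produces a feasible point at distance more than $5k\varepsilon$ from $U$. The next lemma shows that $k$ such points certify large oracle complexity, which accounts for the cube.

**Lemma 12** (Far points are shattered). *Let $w_1,\dots,w_k\in\mathcal X\subseteq RB$. Suppose each $w_j$ has distance more than $5k\varepsilon$ from the span of its predecessors. Then $\mathrm{fat}_{2\varepsilon}\ge k/\log_2(2+R/\varepsilon)$.*

The hard domain is a slightly thickened staircase.

**Lemma 13** (A known staircase is easy). *Let $T\ge2$, let $v_1,\dots,v_T$ be orthonormal, and put $\mathcal X_0=\operatorname{conv}\{\pm\sum_{i\le t}v_i:1\le t\le T\}$. If $\mathcal X_0\subseteq\mathcal X\subseteq\mathcal X_0+\frac18B$, then $\mathrm{Opt}(1/4)=O(T^{1/3}\log T)$.*

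## 6 Discussion

Oracle complexity does not describe what efficient algorithms can achieve on general domains. Polynomial-time optimal methods such as that of [MG26] must use explicit structure of the domain. Without it, the worst-case loss is a factor $\widetilde\Theta(\sqrt d)$ at inverse-polylogarithmic accuracy, and a cube for Euclidean-Lipschitz objectives at any accuracy.

Several points remain open. We do not know whether the factor $\varepsilon^{-2}$ in Theorem 3 is needed, so that theorem is not known to be tight at high accuracy. It also does not improve on cutting planes once $\mathrm{fat}_{c\varepsilon}$ exceeds $\sqrt d$. It would be interesting to find the analogue of the cubic law for $\ell_q$-Lipschitz objectives. We have not optimized the exponent in Theorem 5.

## A Facts used in the proofs

Convex programs over $\mathcal X$ are solved to the stated accuracies by the ellipsoid method [GLS93].

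**Fact A.1** (Isotropic position [Mil15, BK25, LV07]). If the uniform measure on a convex body has mean zero and identity covariance, then the body satisfies (4). From membership calls, one can compute in polynomial time, with probability $1-\delta$, coordinates in which the mean has norm at most $1/4$ and the covariance is within a factor $2$ of the identity. These errors change (4) only by constant factors.

**Fact A.2** (Margin bound [SBWA98, Bar98]). Let $\mathcal H$ be a suitably measurable class of real functions whose fat-shattering dimension at scale $c\eta$ is at most $k$. Draw $n$ independent samples from a distribution $P$. With probability at least $1-\delta$, every $u\in\mathcal H$ that is nonpositive on all samples satisfies
$$P\{u>\eta\}\le C\,\frac{(k+1)\log^2(2n)+\log(1/\delta)}{n}.$$

**Fact A.3** (Centroids [BV04, LV07]). Every halfspace containing the centroid of a log-concave probability density has mass at least $1/e$. For Gaussian $p$, the points $z_t$ of Algorithm 2 can be found by sampling, with probability $1-\delta$. The time is polynomial in $d$, $n$, $\log(1/\delta)$ and the logarithm of the condition number of $p$.

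**Fact A.4** (Wills functional [McM91, Vit96]). For compact convex $D\subset\mathbb R^d$ and $\varsigma>0$,
$$W(D):=(2\pi\varsigma^2)^{-d/2}\int e^{-\operatorname{dist}(y,D)^2/(2\varsigma^2)}\,dy\le\exp\big(\mathbb E\,h_D(Z)/\varsigma\big).$$

**Fact A.5** (Weighted list decoding [GS99]). Given nonnegative rational weights $w=(w_{\alpha,\beta})_{\alpha,\beta\in\mathbb F_q}$ and $\lambda\le q$, one can list in polynomial time all polynomials $u$ of degree less than $\lambda$ with $\sum_\alpha w_{\alpha,u(\alpha)}>2\sqrt\lambda\,|w|$. The factor $2$ allows for rounding the weights to polynomially bounded integers.

## B Proofs from Section 3

**Proof of Lemma 6.** Let $\xi\ne0$ be blind at stage $s$, and let $t>s$. By (1) and the triangle inequality,
$$N(\pi_t\xi)+r_t|\xi|\le N(\pi_s\xi)+r_s|\xi|+(t-s)(A\rho-2A\rho)|\xi|<h_s(\xi).$$
Hence $h_T=h_s$ in a neighborhood of $\xi$. At $\xi=0$, both functions vanish and have least-norm subgradient $0$.

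We now show by induction that the two runs agree. A call to the support function receives the same answer in both, by the previous paragraph.

For a gauge call at $x$, the truncated answer consists of $\max\{\langle\xi,x\rangle:h_s(\xi)\le1\}$ and its shortest maximizer $\xi^*$. The set $\{h_T\le1\}$ is contained in $\{h_s\le1\}$, and it contains $\xi^*$ because $\xi^*$ is blind. The true answer is therefore the same.

Let $x$ be a first-order query or the output in stage $s$, with probe $\xi$. The runs agree so far, so $x\in\mathcal X$. Since $\pi_t\xi=0$ for $t\le s$,
$$|\xi|^2=\langle\xi,x\rangle\le h_T(\xi)=h_s(\xi)=r_0|\xi| .$$
Consequently,
$$|\langle v_i,x\rangle|=|\langle v_i,\xi\rangle|\le\rho r_0\qquad(i>s).\tag{5}$$
As $\gamma>2\rho r_0$, every piece of $\phi_T$ with index $t>s+1$ is strictly below piece $s+1$ at $x$. Thus $\phi_T=\phi_{s+1}$ near $x$, which completes the induction.

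The output $\hat x$ is produced in a stage $s<T$. By (5),
$$\phi_T(\hat x)\ge-\rho r_0-\gamma T\ge-4T\rho r_0=-16A\rho^2T^2\ge-4/9 .$$
On the other hand, $x^\star=-\sum_tv_t$ satisfies $\langle x^\star,\xi\rangle\le N(\pi_T\xi)\le h_T(\xi)$ for all $\xi$, by (1). So $x^\star\in\mathcal X$, and $\phi_T(x^\star)\le-1$. ∎

**Proof of Lemma 7.** Each index lies in $L$ dyadic intervals, so $N(e_i)=\sqrt L$. The full interval is dyadic, which gives the second part of (1).

Setting the coordinates after $t$ to zero cuts at most $L$ dyadic intervals. The remaining part of each is a disjoint union of at most $L$ dyadic intervals. By Cauchy–Schwarz, each cut interval contributes at most $L\,N(\pi_T\xi)^2$ to $N(\pi_t\xi)^2$. Therefore
$$N(\pi_t\xi)\le\sqrt{1+L^2}\,N(\pi_T\xi)\le2L\,N(\pi_T\xi).$$

Define the inner-product norm $E(\xi)=(N(\pi_T\xi)^2+r_T^2|\xi|^2)^{1/2}$. Since $r_0=2r_T$,
$$E(\xi)\le h_T(\xi)\le2L\,N(\pi_T\xi)+2r_T|\xi|\le3L\,E(\xi).$$
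By duality, $\|\cdot\|_{\mathcal X}$ is within a factor $3L$ of the dual norm $E^*$. In that inner product, $\mathcal X$ has radius at most $3L$ and subgradients in $\mathcal G$ have norm at most $1$. The projected subgradient method thus needs $O(L^2/\varepsilon^2)$ queries.

Finally, $h_T(v_t)\le A+r_0\le2A$, which gives the Lipschitz bound. ∎

## C Proofs from Section 4

**Proof of Lemma 8.** Let $\Phi_t(Z)$ be the optimal value of the program defining $\mathsf C(K_t)$. It is a Lipschitz function whose gradient is the maximizer. Gaussian integration by parts gives $\mathsf C(K_t)=\mathbb E[Z\Phi_t(Z)]$.

Choose unit vectors $u_t$ with $\langle u_t,\mathsf C(K_{t-1})-\mathsf C(K_t)\rangle=|\mathsf C(K_{t-1})-\mathsf C(K_t)|$. Nesting gives $\Phi_{t-1}\ge\Phi_t$. The total movement is therefore
$$\sum_t\mathbb E\big[\langle u_t,Z\rangle(\Phi_{t-1}-\Phi_t)\big]\le\Big\|\max_t|\langle u_t,Z\rangle|\Big\|_{L^2}\,\|\Phi_0-\Phi_J\|_{L^2}.$$
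The first factor is at most $C\sqrt{\log(2J)}$. By (4),
$$0\le\Phi_0-\Phi_J\le h_{\mathcal X}(Z)+h_{\mathcal X}(-Z)+C .$$
The function $h_{\mathcal X}$ is $Cd$-Lipschitz and has mean at most $dL_d$. By the Gaussian Poincaré inequality, the second factor is at most $CdL_d$. ∎

**Proof of Lemma 9.** A sampled point differs from $y$ by $\eta(\xi-y)$, with $\xi,y\in\mathcal X$. The normalization then gives $|F(y)-f(y)|\le\eta$.

By (4), the gauge is $C$-Lipschitz, so Gaussian concentration gives $\mathbb P(\sigma Z\notin\mathcal X)\le\eta$. Hence $P_y$ is within total variation $\eta$ of $\mathcal N((1-\eta)y,\eta^2\sigma^2I)$. The Gaussians corresponding to $y$ and $y'$ are at distance at most $|y-y'|/(2\eta\sigma)$. This proves the second claim.

For the last claim, fix $\xi$ and put
$$x=(1-\eta)y+\eta\xi,\qquad w=(1-\eta)z+\eta\xi,\qquad x'=(1-\tau)x+\tau w .$$
Then $x\sim P_y$ and $x'\sim P_{y'}$. Since $a_{x'}$ is affine and $a_{x'}\le f$,
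$$f(x')=(1-\tau)a_{x'}(x)+\tau a_{x'}(w)\le(1-\tau)f(x)+\tau\big(a_{x'}(z)+\eta\big).$$
Taking expectations finishes the proof. ∎

**Proof of Proposition 10.** A report that $f^\star>\ell$ is correct because $m\le f$.

*Implementation.* If the algorithm does not stop, then $m(w)\le\ell+\eta/2$. Since $m$ varies by at most $1$ on $\mathcal X$, the set $K$ contains $w+\frac\eta2(\mathcal X-w)$, and so it contains a known ball of radius $c\eta$.

The program defining $\mathsf C(K)$ is $d^{-2}$-strongly concave. The ellipsoid method therefore returns a point of $K$ within $1/(2J)$ of its maximizer in polynomial time. The maximizers lie in $CdB$. Averaging over polynomially many independent draws of $Z$ thus gives $\widehat{\mathsf C}(K)$ with probability at least $1-\delta'$. The noise $\xi$ is sampled by rejection.

*Number of queries.* Fix $t$ and condition on the history up to step 2(a). The queried points of this step are independent samples from $P_{\tilde y_t}$. Consider the functions
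$$x\mapsto a_x(z)-\ell-\eta,\qquad z\in\mathcal X .$$
Each has the form $\langle\nabla f(x),z\rangle$ plus a term independent of $z$, which can be absorbed in the thresholds. Their fat-shattering dimension at scale $c\eta$ is therefore at most $k=\mathrm{fat}_{c\eta}$.

Apply Fact A.2 with a sample size $n^*=\widetilde O((k+1)n_0)$ that is a multiple of $n_0$. With probability at least $1-\delta'$, once $n^*$ tangents of this step have been stored, every $z\in K$ satisfies
$$P_{\tilde y_t}\{x:a_x(z)>\ell+2\eta\}\le\frac1{2n_0}.$$
Each later attempt then passes test (c) with conditional probability at least $1/2$. Except with probability $2\delta'$, the step uses at most $n^*+n_0\lceil\log_2(1/\delta')\rceil$ queries. Multiplying by $J=\widetilde O(\sqrt d/\eta)$ gives the stated bound.

Since $k\le d$, the number of attempts is polynomial. We abort if the budget for $k=d$ is exceeded, so the running time is always polynomial.

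*Accuracy.* A candidate whose violation probability exceeds $\eta$ passes test (c) with probability at most $(1-\eta)^{n_0}\le\delta'$. By a union bound over all attempts, all the preceding events hold together with probability at least $1-\delta$. On that event, for every $t$,
$$P_{\tilde y_t}\{x:a_x(z_t)>\ell+2\eta\}\le\eta .$$

Put $\Delta_t=|z_t-z_{t-1}|$, so that $|y_t-\tilde y_t|=\tau\Delta_t$. By Lemma 9, the same set has $P_{y_t}$-probability at most $3\eta+\tau\Delta_t/(2\eta\sigma)$. We always have $a_x(z_t)\le f(z_t)\le f(0)+1\le\ell+2$. It follows that
$$\mathbb E_{x\sim P_{y_t}}a_x(z_t)\le\ell+8\eta+\frac{\tau\Delta_t}{\eta\sigma}.$$
For $D_t=F(y_t)-\ell-9\eta$, Lemma 9 now gives
$$D_t\le(1-\tau)D_{t-1}+\frac{\tau^2\Delta_t}{\eta\sigma},\qquad D_0\le2 .$$

The sets $K$ are nested. Lemma 8 holds for every nested sequence, including the random one produced here, and each $z_t$ is within $1/J$ of the exact selector. Hence
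$$\sum_t\Delta_t\le CdL_d\sqrt{\log(2J)}+2\le M,$$
provided the constant in $M$ is large enough. Therefore
$$D_J\le2e^{-\tau J}+\frac{\tau^2M}{\eta\sigma}\le2\eta ,$$
and $f(y_J)\le F(y_J)+\eta\le\ell+12\eta$. ∎

## D Proofs from Section 5

**Proof of Lemma 11.** Every cut satisfies $|g_t|\le1$ and $\langle g_t,w-z_t\rangle\le-\varepsilon/8$. For a feasibility cut this holds by construction. For a subgradient cut it follows from $\langle g_t,w-x_t\rangle\le-\varepsilon/2$ and $|x_t-z_t|\le\varepsilon/4$.

Under $\mathcal N(w,\varsigma^2I)$, each cut is violated with probability at most $e^{-(\varepsilon/8)^2/(2\varsigma^2)}=1/(2n)$. So $H_n$ has probability at least $1/2$. On the other hand, $p(H_n)\le(3/4)^n$. The data-processing inequality bounds the divergence from below by
$$\frac n2\log\frac43-\log2\ge\frac n7-1 .\qquad∎$$

**Proof of Lemma 12.** Put $r=5k\varepsilon$, and note that $r<R$. For $S\subseteq\{1,\dots,k\}$, let $V(S)$ be the volume of the parallelepiped spanned by $(w_i)_{i\in S}$, with $V(\emptyset)=1$. Choose $S$ to maximize $V(S)(2/r)^{|S|}$.

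The full set gives a value of at least $2^k$, while $V(S)\le R^{|S|}$. Hence
$$|S|\ge\frac{k}{\log_2(2R/r)}\ge\frac{k}{\log_2(2+R/\varepsilon)} .$$

By maximality, each $w_i$ with $i\in S$ has distance $\theta_i\ge r/2$ from the span of the other vectors indexed by $S$. Let $g_i$ be the unit vector along its component orthogonal to that span. For $S'\subseteq S$, the point $k^{-1}\sum_{j\in S'}w_j$ lies in $\mathcal X$, because $0\in\mathcal X$. Its inner product with $g_i$ is $\theta_i/k$ if $i\in S'$, and $0$ otherwise. The thresholds $\theta_i/(2k)$ give margin at least $r/(4k)>\varepsilon$. So $(g_i)_{i\in S}$ is $2\varepsilon$-shattered. ∎

**Proof of Lemma 13.** Run $\mathrm{Cut}(\mathcal X_0,p,1/4,n)$ with exact centroids and the log-concave prior
$$p(y)\propto e^{-\operatorname{dist}(y,\mathcal X_0)^2/(2\varsigma^2)} .$$
For $w\in\mathcal X_0$, the density of $\mathcal N(w,\varsigma^2I)$ is at most $W(\mathcal X_0)\,p$ pointwise. Its divergence from $p$ is thus at most $\log W(\mathcal X_0)$.

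Let $b=\lceil T^{2/3}\rceil$. Split each partial sum $\sum_{i\le t}v_i$ at the last multiple of $b$. This gives $\mathcal X_0\subseteq D_1+D_2$, where:

- $D_1$ lies in a ball of radius $\sqrt T$ in a subspace of dimension $k\le T^{1/3}$;
- $D_2$ is the convex hull of at most $2T$ vectors of norm at most $\sqrt b$.

Cover $D_1$ by $(3\sqrt T)^k$ unit balls of that subspace. The functional $W$ is monotone, translation invariant and subadditive over unions. Fact A.4 gives
$$\log W(\mathcal X_0)\le k\log(3\sqrt T)+\frac{\sqrt k+\sqrt{2b\log(2T)}}{\varsigma}\le CT^{1/3}\Big(\log T+\sqrt{\log T\,\log(2n)}\Big).$$
For $n=\lceil C_1T^{1/3}\log T\rceil$ with $C_1$ large, this is less than $n/7-1$.

Let $w$ minimize $f$ on $\mathcal X_0$. By Lemma 11, either the routine stops at an optimal point, or some query satisfies
$$f(x_t)<a_{x_t}(w)+\tfrac18\le f(w)+\tfrac18\le f^\star+\tfrac14 .$$
We return the best query. ∎

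## E Proofs of final results from Section 2

For Theorems 2 and 4(b), choose $v_1,\dots,v_T$ uniformly among orthonormal families, with $d\ge2T$. Fix the algorithm's random seed. In the truncated run, every probe of stage $s$ is a function of $v_1,\dots,v_s$. Given these, each $v_i$ with $i>s$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. There are at most $Q+T$ probes, so
$$\mathbb P(\text{some probe is not blind})\le2T(Q+T)\,e^{-\rho^2d/4}.\tag{6}$$
The radii given to the algorithm can be chosen independently of the $v_i$.

**Proof of Theorem 2.** Round $T$ up to a power of two. Use the dyadic norm (3), with $\rho=1/(6AT)$ and $f=\phi_T/(2A)$. Here $L=O(\log d)$ and $A=O(\sqrt{\log d})$, so Lemma 7 gives (a).

The assumption on $T$, with $c$ small, makes (6) at most $0.1$. By Lemma 6, the error then exceeds $1/(4A)$ with probability at least $0.9$. This gives (b). ∎

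**Proof of Theorem 3.** Compute coordinates satisfying (4), which leaves $\mathrm{fat}_\alpha$ unchanged. Query the origin and set $\eta=\varepsilon/13$.

Maintain an interval $[\ell_-,\ell_+]$ with $f^\star\ge\ell_-$, together with a point of value at most $\ell_++12\eta$. Start from $[f(0)-1,f(0)]$ and the origin. Run Algorithm 1 at the midpoint. By Proposition 10, the midpoint can replace one of the endpoints.

After $\lceil\log_2(1/\eta)\rceil$ runs, the stored point has error at most $13\eta$. Dividing the failure probability among the runs and the rounding step changes only logarithmic factors. ∎

**Proof of Theorem 4.** (a) We may assume $\varepsilon\le R$, since otherwise the origin is an $\varepsilon$-minimizer. Put $\Lambda=\log_2(2+R/\varepsilon)$ and query the origin. For $k=1,2,4,\dots$, set $U=\{0\}$ and $n=\lceil C_0k^2\Lambda\rceil$, and repeat the following phase $k$ times.

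1. Run $\mathrm{Cut}(\mathcal X,p,\varepsilon,n)$, where $p$ is the centered Gaussian with variance $R^2$ on $U$ and $\varsigma^2$ on $U^\perp$.
2. Let $m$ be the maximum of all tangents seen, and let $f_{\rm best}$ be the least value seen. Find $w\in\mathcal X$ with $m(w)\le\min_{\mathcal X}m+\varepsilon/2$.
3. If $m(w)\ge f_{\rm best}-\varepsilon/2$, return the best query. Otherwise replace $U$ by the span of $U$ and $w$.

When the algorithm returns, $f^\star\ge\min_{\mathcal X}m\ge f_{\rm best}-\varepsilon$, so its output is correct.

Suppose that a phase does not return, and that $k\le2+R/\varepsilon$. Then $w$ satisfies the hypothesis of Lemma 11. If $\operatorname{dist}(w,U)\le5k\varepsilon$, the formula for the divergence between Gaussians gives
$$\frac n7-1\le k\log\frac R\varsigma+\frac12+\frac{\operatorname{dist}(w,U)^2}{2\varsigma^2}\le k\log\frac R\varsigma+\frac12+1600\,k^2\log(2n).$$
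This is false when $C_0$ is a large universal constant. Hence $\operatorname{dist}(w,U)>5k\varepsilon$.

If all $k$ phases fail, then $5k\varepsilon<R$, so the next guess $2k$ is also at most $2+R/\varepsilon$. Moreover, Lemma 12 gives $k\le\Lambda\,\mathrm{fat}_{2\varepsilon}$. The last guess is therefore at most $2\Lambda(1+\mathrm{fat}_{2\varepsilon})$.

The guess $k$ costs at most $kn=O(k^3\Lambda)$ queries. Summing over the guesses and using Fact 1 gives the stated bound. Efficiency follows from Fact A.3 and $\mathrm{fat}_{2\varepsilon}\le d$.

(b) Use the construction (2) with
$$N(\alpha)=\max_t\Big|\sum_{i\le t}\alpha_i\Big|,\qquad A=1,\qquad\rho=\frac1{32T}.$$
Then (1) holds, $r_0=1/8$, and $f=\phi_T$ is $1$-Lipschitz in the Euclidean norm. With $\mathcal X_0$ as in Lemma 13, we have $N(\pi_t\xi)\le N(\pi_T\xi)=h_{\mathcal X_0}(\xi)$. Hence $\mathcal X_0\subseteq\mathcal X\subseteq\mathcal X_0+\frac18B$, and Lemma 13 bounds $\mathrm{Opt}(1/4)$.

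The assumption on $d$ makes (6) at most $0.1$, and Lemma 6 gives the lower bound. ∎

**Proof of Theorem 5.** We replace the random vectors by encodings of a hash chain in the style of [Lam81]. Let $\psi$ be a one-way permutation of $\{0,1\}^\lambda$. Take a power of two $T\in[\lambda^3,2\lambda^3)$, the dyadic norm (3), and $\rho=1/(6AT)$. Let $q$ be the least power of $4$ with $q\ge4\lambda/\rho^2$, and put $d=Tq^2$. Then $d=\widetilde O(\lambda^{17})$, so $T\ge d^{1/6}$ for large $\lambda$.

Draw $\omega_T\in\{0,1\}^\lambda$ uniformly, and set $\omega_{t-1}=\psi(\omega_t)$. Split the coordinates into $T$ blocks, each indexed by $\mathbb F_q^2$. Regard $\omega_t$ as the coefficient vector of a polynomial over $\mathbb F_q$ of degree less than $\lambda$. Let $v_t$ be $q^{-1/2}$ times the indicator of the graph of this polynomial, placed in block $t$. These vectors are orthonormal, so Lemma 7 applies to $\mathcal X$ and $f=\phi_T/(2A)$. The description of the norm is $\omega_0$.

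Since $\rho\sqrt q\ge2\sqrt\lambda$, we can apply Fact A.5 to the positive and negative parts of each block of a rational vector $\xi$. This yields, in polynomial time, lists that contain every $\omega_t$ with $|\langle v_t,\xi\rangle|>\rho|\xi|$. A candidate $\omega$ for block $t$ equals $\omega_t$ exactly when $\psi^t(\omega)=\omega_0$.

(a) Given $\xi$, let $s$ be the largest index for which $\omega_s$ is recovered, with $s=0$ if there is none. Then $\xi$ is blind at stage $s$, so $h_T(\xi)=h_s(\xi)$ by Lemma 6. Iterating $\psi$ gives $v_1,\dots,v_s$, and hence this value and a subgradient. The ellipsoid method then evaluates $\|\cdot\|_{\mathcal X}$ to any precision.

(b) Suppose that a polynomial-time algorithm with fewer than $T$ first-order queries reaches error at most $1/(4A)$ with probability $\beta$. It makes no geometric calls, so each stage has a single probe. By Lemma 6, with probability at least $\beta$ some probe of its truncated run is not blind.

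Given a challenge $y=\psi(\omega)$ with $\omega$ uniform, choose $s$ uniformly from $\{0,\dots,T-1\}$ and set $\omega_s=y$. This has the correct distribution, because $\psi$ is a permutation. Compute $\omega_{s-1},\dots,\omega_0$, and simulate the truncated run up to the probe of stage $s$. This requires only $v_1,\dots,v_s$.

With probability at least $\beta/T$, that probe is not blind. Decoding it then recovers some $\omega_i$ with $i>s$, and $\psi^{\,i-s-1}(\omega_i)=\omega$. We have inverted $\psi$ in polynomial time with probability at least $\beta/T$. Hence $\beta$ is negligible. ∎
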